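\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Density of quantum representations]{Quantum representations of simple modular categories are dense in large genus}
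\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CB$ be a unitary modular category that is not pointed and has no proper nontrivial fusion subcategory. We find the closure of its mapping class group representations in every genus $g\ge 2(\dim\CB)^8$. Apart from an exponentially small summand, which is present only if $\CB$ has nontrivial connected \'etale algebras, the image on each irreducible constituent is dense in the full projective unitary, special orthogonal or symplectic group. This extends, in large genus, the $SO(3)$ density theorem of Larsen and Wang to quantum groups of higher rank and to categories such as the Haagerup center. The proof expresses the invariant tensors in terms of domain walls between copies of $\CB$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mapping class groups act on the state spaces of a finite gauge theory through finite quotients. Larsen and Wang \cite{lw} found that the $SO(3)$ Reshetikhin--Turaev theories at primes $r\ge5$ lie at the other extreme: in each genus $g\ge2$ the image is dense in the projective unitary group. Their proof depends on the explicit structure of these theories, and the problem of finding the closure for other modular categories has remained open, even for quantum groups of higher rank. To our knowledge, the density theorems available outside type $A_1$ concern braid groups \cite{flw,haag}, and the general results only separate finite images from infinite ones \cite{lr1,lr2}.

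We solve this problem in large genus for all simple unitary modular categories (see Definition \ref{def:simple}). Let $\CB$ be such a category, and let $V_g(\CB,y)$ be the state space of a surface of genus $g$ with one boundary circle labelled by a simple object $y$. The case $y=\one$ is that of a closed surface. \'Etale algebras in $\CB$ are a known source of reducibility \cite{af}. Discarding their contribution leaves a subrepresentation $V_g^\new(\CB,y)$ (see Definition \ref{def:new}). It has relative codimension $O(2^{-g})$, and it is the whole space if $\CB$ has no nontrivial connected \'etale algebra. Our main result, Theorem \ref{thm:density}, says that for $g\ge2(\dim\CB)^8$ the image of the mapping class group on every irreducible constituent $W$ of $V_g^\new(\CB,y)$ is dense in $PU(W)$, $PSO(W)$ or $PSp(W)$. The last two cases require $\CB$ to be equivalent to its mirror image, and there are at most $|\Aut^{br}(\CB)|$ constituents.

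A compact group can be recognized from its invariant tensors. To compute these we take as a model the stable classification of finite covers of surfaces \cite{dt}, translated as follows.
\begin{center}
\begin{tabular}{|c||c|}
\hline
homomorphisms $\pi_1(\Sigma_g)\to G$ & the object $F^{\otimes g}$, $F=\bigoplus_x x\otimes x^*$ \\
\hline
mapping class group orbits & coinvariants $R_g$ of $F^{\otimes g}$ \\
\hline
adding a trivially mapped handle & multiplying by $u:\one\to F$ \\
\hline
pigeonhole principle & an operator inequality \\
\hline
\end{tabular}
\end{center}
Section \ref{sec:prelim} collects what we need on \'etale algebras, quantum representations and compact groups. The proof occupies Section \ref{sec:main} and has four steps: (1) we fold the tensor factors into a single category $\CD=\CB^{\boxtimes4}\boxtimes\overline\CB^{\boxtimes4}$, and show that its coinvariants stabilize to a commutative algebra $T$ in $\CD$; (2) each direct factor of $T$ either annihilates the new vectors or is a Lagrangian algebra which joins the eight factors of $\CD$ in pairs; (3) every invariant tensor is therefore a sum of products of bilinear forms; (4) by a theorem of Guralnick and Tiep \cite{gt}, only the full classical groups have so few invariants.

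It follows that different constituents move independently (Corollary \ref{cor:joint}). We also obtain a criterion for density in the whole group $PU(V_g(\CB,y))$ (Corollary \ref{cor:full}), which holds for $G_2$ at all but finitely many levels. In the language of topological phases, Dehn twists then form a universal set of gates on the ground state space.

We make no attempt to optimize the bound on the genus. We do not describe the closure on the discarded summand, and we do not treat modular categories with nontrivial symmetric subcategories. The theorem quoted from \cite{gt} depends on the classification of finite simple groups.

\section{Preliminaries} \label{sec:prelim}

All categories are $\mathbb C$-linear. For a unitary modular category $\CB$, we write $\CO(\CB)$ for a set of representatives of the simple objects, $d_x>0$ for the dimension of $x$, and $\dim\CB=\sum_x d_x^2$. The braiding is $c$, the twist is $\theta$, and $c^2_{x,y}=c_{y,x}c_{x,y}$. The normalized $S$-matrix is symmetric and unitary, and $S_{x\one}>0$. The complex conjugate category $\overline\CB$ is equivalent to $\CB$ with the reversed braiding.

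\subsection{Modular categories}

\begin{defn} \label{def:simple}
A unitary modular category is {\it simple} if it is not pointed and its only fusion subcategories are $\Vect$ and itself.
\end{defn}

The invertible objects generate a fusion subcategory, so $\one$ is the only invertible object of a simple category.

\begin{lem} \label{lem:subproduct}
Let $\CB_1,\dots,\CB_s$ be simple. Every fusion subcategory of $\CB_1\boxtimes\cdots\boxtimes\CB_s$ is the product of some of the factors. In particular, $\Vect$ is the only symmetric one.
\end{lem}

\begin{proof}
Suppose the subcategory contains a simple object $x=x_1\boxtimes\cdots\boxtimes x_s$ with $x_i\not\simeq\one$. As $x_i$ is not invertible, $x\otimes x^*$ has a nontrivial simple summand lying in $\CB_i$. This summand generates $\CB_i$.
\end{proof}

\begin{lem} \label{lem:pigeon}
Let $x_1,\dots,x_g$ be objects of a unitary modular category $\CD$. For $0\le i<j\le g$, let $P_{ij}\in\End(x_1\otimes\cdots\otimes x_g)$ be the projection onto the part where $x_{i+1},\dots,x_j$ fuse to $\one$. If $g+1>\dim\CD$, then $\sum_{i<j}P_{ij}$ is invertible.
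\end{lem}

\begin{proof}
Put $P_{ii}=\Id$ and $P_{ji}=P_{ij}$. For $z\in\CO(\CD)$ and $0\le j\le g$, let $M_j^z$ be the double braiding of $z$ with $x_1\otimes\cdots\otimes x_j$. It is a unitary automorphism of $z\otimes x_1\otimes\cdots\otimes x_g$. The partial trace $\tr_z((M_i^z)^\dagger M_j^z)$ is a loop labelled $z$ around the strands between positions $i$ and $j$. By modularity,
$$\sum_z d_z\tr_z((M_i^z)^\dagger M_j^z)=\dim\CD\cdot P_{ij}.$$
Sum over $i$ and $j$, and set $M^z=\sum_jM^z_j$. Each operator $\tr_z((M^z)^\dagger M^z)$ is positive, and for $z=\one$ it equals $(g+1)^2$. Hence
$$(g+1)+2\sum_{i<j}P_{ij}\ \ge\ \frac{(g+1)^2}{\dim\CD}\ >\ g+1. \qedhere$$
\end{proof}

\begin{rem}
Lemma \ref{lem:pigeon} takes the place of the fact that a long word in a finite group has a subword equal to the identity. A pigeonhole argument of this kind is used in \cite{dt} to split a trivial handle off a finite cover.
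\end{rem}

\subsection{\'Etale algebras} \label{sec:etale}

We use the following facts from \cite[Section 3]{dmno}. An algebra in a modular category $\CB$ is {\it \'etale} if it is commutative and separable. It is then a product of {\it connected} \'etale algebras, that is, of those with $\dim\Hom(\one,A)=1$. Up to isomorphism there are finitely many connected ones.

Let $A$ be connected \'etale with multiplication $m$. The pairing $A\otimes A\to A\to\one$ is nondegenerate. The left $A$-modules form a fusion category under $\otimes_A$, in which $M$ has Frobenius--Perron dimension $d_M/d_A$. The free module functor $A\otimes-$ is a central tensor functor. A module is {\it local} if its action is unchanged by precomposition with $c^2_{A,M}$. The local modules form a nondegenerate braided category $\CB_A^0$ of dimension $\dim\CB/d_A^2$, and $A$ is {\it Lagrangian} if $\CB_A^0\simeq\Vect$.

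We denote by $(A\otimes x)^0$ the sum of the local simple summands of $A\otimes x$, and by $e_x\in\End_A(A\otimes x)$ the projection onto it.

\begin{lem} \label{lem:local}
Let $\rho:A\otimes x\otimes w\to M$ be a map of left $A$-modules such that $\rho\circ(c^2_{A,x}\otimes\Id_w)=\rho$. Then $\rho\circ(e_x\otimes\Id_w)=\rho$.
\end{lem}

\begin{proof}
Replacing $M$ by $M\otimes w^*$, we may assume $w=\one$. Let $\mu$ be the action on $M$. We have $c^2_{A,A\otimes x}=(c_{A,A}\otimes\Id)(\Id\otimes c^2_{A,x})(c_{A,A}\otimes\Id)$ and $mc_{A,A}=m$, so
\begin{align*}
\rho(m\otimes\Id)c^2_{A,A\otimes x}
&=\mu(\Id\otimes\rho c^2_{A,x})(c_{A,A}\otimes\Id)\\
&=\mu(\Id\otimes\rho)(c_{A,A}\otimes\Id)=\rho(m\otimes\Id).
\end{align*}
Thus the image of $\rho$ is local, and $\rho$ kills every nonlocal simple summand.
\end{proof}

\begin{prop} \label{prop:radical}
Every commutative algebra $T$ in a modular category is a finite product of algebras $T'$, each of which admits a connected \'etale algebra $A$ and algebra maps $A\to T'\to A$ with composite $\Id_A$.
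\end{prop}

\begin{proof}
Let $J$ be the largest nilpotent ideal of $T$. An algebra in a finite tensor category with no nonzero nilpotent ideal is exact \cite{cst}. So $T/J$ has a semisimple module category, and is therefore \'etale \cite[Proposition 2.7]{dmno}. The map $T\to T/J$ splits as a map of objects, its kernel is nilpotent, and its target is separable. By the Wedderburn--Malcev theorem for monoidal categories \cite{ams}, it has an algebra section. Write $T/J$ as a product of connected algebras. The images of the corresponding idempotents under the section decompose $T$ as required.
\end{proof}

A braid-reversing equivalence $\phi:\CC\to\CC'$ of braided fusion categories defines a connected \'etale algebra $L_\phi=\bigoplus_{x\in\CO(\CC)}x\boxtimes\phi(x)^*$ in $\CC\boxtimes\CC'$. It is Lagrangian when $\CC$ is nondegenerate. We write $A\cap\CC$ for the largest subobject of $A$ lying in $\CC$.

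\begin{thm}[{\cite[Theorem 3.6]{dno}}] \label{thm:dno}
Let $A$ be a connected \'etale algebra in a product $\CC_1\boxtimes\CC_2$ of braided fusion categories. Then $A_i=A\cap\CC_i$ is connected \'etale. As an algebra in $(\CC_1)^0_{A_1}\boxtimes(\CC_2)^0_{A_2}$, $A$ is isomorphic to $L_\phi$ for a braid-reversing equivalence $\phi$ between fusion subcategories of the two factors.
\end{thm}

\begin{defn}
A {\it matching algebra} in $\CB_1\boxtimes\cdots\boxtimes\CB_s$ is a product $\boxtimes\,L_{\phi_{ij}}$, taken over a collection of disjoint pairs $\{i,j\}$ with braid-reversing equivalences $\phi_{ij}:\CB_i\to\CB_j$. It is {\it perfect} if the pairs cover $\{1,\dots,s\}$.
\end{defn}

\begin{cor} \label{cor:matching}
Let $\CB_1,\dots,\CB_s$ be simple, and let $A$ be a connected \'etale algebra in their product with $A\cap\CB_i=\one$ for all $i$. Then $A$ is a matching algebra.
\end{cor}

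\begin{proof}
Apply Theorem \ref{thm:dno} with $\CC_1=\CB_1$. By induction on $s$, $A_2$ is a matching algebra, so $(\CC_2)^0_{A_2}$ is the product of the unmatched factors of $\CC_2$. The source of $\phi$ is $\Vect$ or $\CB_1$. In the first case $A=A_2$. In the second case the target of $\phi$ is a single unmatched factor by Lemma \ref{lem:subproduct}, and $A=L_\phi\boxtimes A_2$.
\end{proof}

\subsection{Quantum representations} \label{sec:quantum}

Let $\Sigma_g$ be the boundary connected sum of $g$ one-holed tori, and let $\Gamma_g$ be its mapping class group. It is generated by Dehn twists supported on one handle or on two adjacent handles. It acts transitively on nonseparating simple closed curves, and it is perfect for $g\ge3$ (see \cite{fm}).

Let $\CB$ be a unitary modular category. Put
$$F=\bigoplus_{x\in\CO(\CB)}x\otimes x^*,\qquad V_g(\CB,y)=\Hom_\CB(y,F^{\otimes g}),$$
and let $u:\one\to F$ be the inclusion of the summand $x=\one$. The Reshetikhin--Turaev construction assigns to each $\gamma\in\Gamma_g$ an automorphism of $F^{\otimes g}$, defined up to a root of unity, which we also call $\gamma$. This makes $V_g(\CB,y)$ a projective unitary representation of $\Gamma_g$. For $y=\one$ it factors through the mapping class group of the closed surface. The construction respects Deligne products and complex conjugation. We need the following standard properties, in which all formulas for mapping classes hold up to roots of unity (see \cite{bk,lyu,turaev}).
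\begin{enumerate}
\item[(Q1)] An element $(\gamma,\gamma')$ of $\Gamma_g\times\Gamma_h\subset\Gamma_{g+h}$ acts as $\gamma\otimes\gamma'$. The braiding $c_{F^{\otimes g},F^{\otimes h}}$ is the action of an element of $\Gamma_{g+h}$.
\item[(Q2)] Each simple closed curve $\delta$ has a projection $P_\delta\in\End(F^{\otimes g})$ onto the trivial label, and $\gamma P_\delta\gamma^{-1}=P_{\gamma\delta}$.
\item[(Q3)] Cutting $\Sigma_g$ along its $g$ meridians gives a disc with $2g$ holes. These correspond to the tensor factors in
$$F^{\otimes g}=\bigoplus x_1\otimes x_1^*\otimes\cdots\otimes x_g\otimes x_g^*.$$
For a curve $\delta$ in this disc, braid the enclosed factors together. Then $P_\delta$ projects onto the part where they fuse to $\one$, and a Dehn twist about $\delta$ acts by the twist of their tensor product.
\item[(Q4)] Some $\sigma\in\Gamma_1$ acts on $\Hom(\one,F)$ by the $S$-matrix in the basis $\{\coev_x\}$.
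\end{enumerate}

For an object $z$, let $\tau_z$ be the automorphism of $z\otimes F^{\otimes g}$ given on each summand by $c^2_{z,x_1}\otimes\Id$. It is natural in $z$. If $M$ is a left module over an algebra $A$ and $\pi:F^{\otimes g}\to M$ is a morphism, we write $\widehat\pi:A\otimes F^{\otimes g}\to M$ for the associated module map.

\begin{defn} \label{def:new}
Let $A$ be connected \'etale. A morphism $\pi$ from $F^{\otimes g}$ to a left $A$-module is {\it $A$-condensed} if $\widehat{\pi\gamma}\circ\tau_A=\widehat{\pi\gamma}$ for all $\gamma\in\Gamma_g$. A vector $v\in V_g(\CB,y)$ is {\it new} if $\pi v=0$ for every connected \'etale $A\not\simeq\one$ and every $A$-condensed $\pi$. The new vectors form a subspace $V_g^\new(\CB,y)$.
\end{defn}

If $\pi$ is $A$-condensed, so is $\pi\gamma$. Hence $V_g^\new(\CB,y)$ is a subrepresentation.

\begin{prop} \label{prop:size}
The codimension of $V_g^\new(\CB,y)$ in $V_g(\CB,y)$, for $y$ simple, is at most $(\dim\CB)^g\sum_{A}d_A^{1-g}$, where $A$ runs over the connected \'etale algebras other than $\one$. If $\CB$ is simple, the relative codimension is $O(2^{-g})$.
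\end{prop}

\begin{proof}
Fix $A$. Let $E=\bigoplus_x e_x\otimes\Id_{x^*}\in\End_A(A\otimes F)$, and let $Q$ be its image. With $M$ running over the simple local modules, we have
$$\frac{d_Q}{d_A}=\sum_{x,M}d_x\dim\Hom(x,M)\frac{d_M}{d_A}=d_A\dim\CB_A^0=\frac{\dim\CB}{d_A}.$$
Identify $A\otimes F^{\otimes g}$ with $(A\otimes F)^{\otimes_Ag}$, and let $E_j$ denote $E$ acting on the $j$-th factor. Since the free module functor is central, $E_j$ is conjugate to $E_1$ by a braiding of $F$ with $F^{\otimes(j-1)}$ or its inverse. This is a mapping class by (Q1).

If $\pi$ is $A$-condensed, Lemma \ref{lem:local} gives $\widehat{\pi\gamma}E_1=\widehat{\pi\gamma}$ for all $\gamma$. Hence $\widehat\pi E_j=\widehat\pi$ for all $j$. So every $A$-condensed morphism factors through the same map $F^{\otimes g}\to Q^{\otimes_Ag}$. The target has dimension $d_A(\dim\CB/d_A)^g$ in $\CB$, which bounds the multiplicity of $y$ in it. This proves the first assertion.

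If $\CB$ is simple, then $d_x>1$ for $x\not\simeq\one$, and the Verlinde formula gives $\dim V_g(\CB,y)\sim d_y(\dim\CB)^{g-1}$. The second assertion follows because $d_A\ge2$.
\end{proof}

\subsection{A criterion for density}

\begin{thm}[{\cite[Theorem 1.4]{gt}}] \label{thm:gt}
Let $\dim W\ge7$, and let $\CG$ be $GL(W)$, $O(W)$ or $Sp(W)$. Let $G\subset\CG$ be a Zariski closed subgroup with reductive identity component. If $G$ and $\CG$ have the same invariants in $W^{\otimes4}\otimes(W^*)^{\otimes4}$, then $G\supset[\CG,\CG]$.
\end{thm}

Let $\Gamma$ be a perfect group. A bilinear form on a pair of projective representations of $\Gamma$ is {\it projectively invariant} if each element of $\Gamma$ multiplies it by a scalar. If both representations are irreducible, such a form is unique up to scale. Indeed, the ratio of two nonzero ones is an operator that transforms by a character of $\Gamma$, so Schur's lemma applies.

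Let $W$ be an irreducible projective unitary representation. If $W\otimes W$ has no nonzero projectively invariant form, put $\CG_W=GL(W)$. Otherwise the form is symmetric or skew, and we let $\CG_W$ be its isometry group. We denote by $K(W)$ the image of $[\CG_W,\CG_W]\cap U(W)$ in $PU(W)$. Thus $K(W)$ is $PU(W)$, $PSO(W)$ or $PSp(W)$.

\begin{cor} \label{cor:criterion}
Suppose $\dim W\ge7$, and suppose every invariant functional on $W^{\otimes4}\otimes\overline W^{\otimes4}$ is a linear combination of products of four projectively invariant bilinear forms. Then the closure of the image of $\Gamma$ in $PU(W)$ is $K(W)$.
\end{cor}

\begin{proof}
Each element of $\Gamma$ has unitary lifts in $\CG_W$. Let $H$ be the group of all these lifts and $G$ its Zariski closure, which is reductive. Identify $\overline W$ with $W^*$. By uniqueness, each bilinear form in the hypothesis is a multiple of the evaluation pairing, of the form defining $\CG_W$, or of the dual form. These are all $\CG_W$-invariant, so $G\supset[\CG_W,\CG_W]$ by Theorem \ref{thm:gt}. The topological closure of $H$ is compact and Zariski dense in $G$. It is therefore a maximal compact subgroup, and equals $G\cap U(W)$. So the closure of the image of $\Gamma$ contains $K(W)$. The reverse inclusion holds because $\Gamma$ is perfect.
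\end{proof}

\section{The closure of a quantum representation} \label{sec:main}

In Sections \ref{sec:coinv} and \ref{sec:tensors} we fix simple categories $\CB_1,\dots,\CB_k$, and put
$$\CB_{k+i}=\overline{\CB_i},\qquad \CD=\CB_1\boxtimes\cdots\boxtimes\CB_{2k}.$$
The symbols $F$ and $u$ refer to $\CD$. We use conjugate lifts of each mapping class on $\CB_i$ and $\CB_{k+i}$. The roots of unity then cancel, so $\Gamma_g$ acts linearly on $F^{\otimes g}$ and (Q1)--(Q4) hold exactly.

\subsection{The algebra of coinvariants} \label{sec:coinv}

Let $R_0=\one$, and let $q_g:F^{\otimes g}\to R_g$ be the quotient by the images of all $\gamma-\Id$, $\gamma\in\Gamma_g$. By (Q1), the tensor product induces an associative and commutative multiplication $R_g\otimes R_h\to R_{g+h}$. We write $u:R_g\to R_{g+1}$ for multiplication by $q_1u$.

\begin{prop} \label{prop:stable}
Let $N=\lfloor\dim\CD\rfloor$.
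\begin{enumerate}
\item The map $u:R_{g-1}\to R_g$ is an epimorphism for $g\ge N$.
\item The map $u:R_g\to R_{g+1}$ is an isomorphism for $g\ge2N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\delta$ is the first meridian, the image of $P_\delta$ is $u(\one)\otimes F^{\otimes(g-1)}$. By (Q2) and transitivity, the image of $q_gP_\delta$ is $uR_{g-1}$ for every nonseparating $\delta$. In the disc of (Q3), move the holes labelled $x_1,\dots,x_g$ to the left of the others by a fixed braid. Let $\delta_{ij}$ be the curve which then encloses $x_{i+1},\dots,x_j$. It is nonseparating, because it encloses just one of the two holes of the $j$-th handle. By Lemma \ref{lem:pigeon}, $\sum_{i<j}P_{\delta_{ij}}$ is invertible on every summand of $F^{\otimes g}$. Therefore $R_g=uR_{g-1}$.

(2) Let $I$ be the kernel of $R_1\otimes R_1\to R_2$. The group $\Gamma_{g+1}$ is generated by $\Gamma_g\times\Gamma_1$ and the copy of $\Gamma_2$ on the last two handles. So there are exact sequences
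$$R_{g-1}\otimes I\longrightarrow R_g\otimes R_1\longrightarrow R_{g+1}\longrightarrow0,$$
and left multiplication by $u$ maps each of them to the next. Let $Z_g$ be the kernel of $u$ on $R_g$. For $g\ge N$ the map $R_{g-1}\otimes I\to R_g\otimes I$ is onto by (1), and a diagram chase shows that $Z_g\otimes R_1\to Z_{g+1}$ is onto. Hence $Z_g=Z_N\cdot R_{g-N}$. For $g\ge2N$, part (1) and commutativity give $Z_g=uZ_N\cdot R_{g-N-1}=0$.
\end{proof}

\begin{rem}
The graded algebra $\bigoplus_gR_g$ is modelled on the ring of components of Hurwitz spaces of Ellenberg, Venkatesh and Westerland \cite{evw}. They likewise control their ring by a central element with finite-dimensional kernel and cokernel.
\end{rem}

Let $T$ be the colimit of the $R_g$ along $u$, and let $f_g:F^{\otimes g}\to T$ be the canonical maps. By Proposition \ref{prop:stable}, $T$ is a commutative algebra in $\CD$, and $f_g$ identifies $R_g$ with $T$ for $g\ge2\dim\CD$. Moreover, $f_1u$ is the unit of $T$, and
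\begin{equation} \label{eq:f}
f_g\gamma=f_g\quad(\gamma\in\Gamma_g),\qquad f_{g+h}=m(f_g\otimes f_h).
\end{equation}
We keep the notation $f_g$ for the induced maps to a quotient algebra of $T$.

\begin{lem} \label{lem:condensed}
Let $T'$ be a quotient algebra of $T$, and let $A\to T'$ be an algebra map with $A$ connected \'etale. Then $f_g:F^{\otimes g}\to T'$ is $A$-condensed for every $g\ge1$.
\end{lem}

\begin{proof}
Choose $h$ such that $f_h$ is an epimorphism, and put $z=F^{\otimes h}$. We have $c^2_{z,x}=\theta_{z\otimes x}(\theta_z^{-1}\otimes\theta_x^{-1})$. By (Q3), $\tau_z$ is thus the action of a product of three Dehn twists in $\Gamma_{h+g}$. By \eqref{eq:f} and the naturality of $\tau$,
$$m(\Id\otimes f_g)\,\tau_{T'}\,(f_h\otimes\Id)=f_{h+g}\tau_z=f_{h+g}=m(\Id\otimes f_g)(f_h\otimes\Id).$$
Cancel the epimorphism $f_h\otimes\Id$ and restrict along $A\to T'$. This gives $\widehat{f_g}\tau_A=\widehat{f_g}$, which suffices because $f_g\gamma=f_g$.
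\end{proof}

\subsection{Invariant tensors} \label{sec:tensors}

Let $A$ be a matching algebra in $\CD$. Write $\CD=\CD_1\boxtimes\CD_2$, where $\CD_1$ is the product of the matched factors, and correspondingly $F=F_1\boxtimes F_2$. Then $A$ is a multiplicity-free Lagrangian algebra in $\CD_1$.

For a simple summand $a$ of $A$, consider the map $a\otimes a^*\hookrightarrow A\otimes A\xrightarrow{m}A$. It does not vanish on $\coev_a$, because the pairing on $A$ is nondegenerate and $d_a\ne0$. Let $t_a$ be its multiple for which $t_a\coev_a$ is the unit of $A$. Set $t_a=0$ for all other simple objects of $\CD_1$. These maps assemble to a morphism $t_A:F_1\to A$. If $A=\boxtimes L_{\phi_{ij}}$, then $t_A$ is the Deligne product of the morphisms $t_{\phi_{ij}}$ defined in the same way from the $L_{\phi_{ij}}$.

For $z\in\CO(\CD_2)$, let $\epsilon_z:z\otimes z^*\to\one$ be the morphism with $\epsilon_z\coev_z=1$.

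\begin{lem} \label{lem:genus-one}
Let $f:F\to A$ satisfy $\widehat f\tau_A=\widehat f$ and $f\sigma=f$. Then
$$f=t_A\boxtimes\sum_z\lambda_z\epsilon_z,$$
where the vector $(\lambda_z)$ is fixed by the $S$-matrix of $\CD_2$.
\end{lem}

\begin{proof}
Let $x=a\boxtimes z$ be simple. The component $x\otimes x^*\to A$ of $f$ corresponds to an $A$-module endomorphism of $A\otimes x$. By Lemma \ref{lem:local} it belongs to $\End_A((A\otimes x)^0)$. The simple local modules are the $A\boxtimes z'$, so $(A\otimes x)^0$ is $A\boxtimes z$ if $a$ is a summand of $A$, and is zero otherwise. Thus the possible components form a space of dimension at most one, which is zero unless $a$ is a summand of $A$. This space contains $t_a\boxtimes\epsilon_z$, since $mc^2_{A,A}=m$. Therefore
$$f=\sum_{a,z}\lambda(a,z)\,t_a\boxtimes\epsilon_z,$$
where $\lambda(a,z)\in\Hom(\one,A)=\mathbb C$ is the value of $f$ on $\coev_{a\boxtimes z}$.

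Choosing one factor from each pair, write $\CD_1=\CE\boxtimes\CE'$ and $A=\bigoplus_{w\in\CO(\CE)}w\boxtimes w'$. If $S$ is the $S$-matrix of $\CE$, then that of $\CE'$, indexed through $w\mapsto w'$, is $\overline S=S^{-1}$. Let $S'$ be the $S$-matrix of $\CD_2$, and let $\Lambda_z$ be the diagonal matrix with entries $\lambda(w\boxtimes w',z)$. By (Q4), the equation $f\sigma=f$ implies
$$\Lambda_zS=S\Delta_z,\qquad\text{where }\Delta_z=\sum_{z'}S'_{zz'}\Lambda_{z'}.$$
Both $\Lambda_z$ and $\Delta_z$ are diagonal, and $S_{w\one}\ne0$ for all $w$. Comparing the columns indexed by $\one$, we see that $\Lambda_z$ is a scalar $\lambda_z$. The displayed equation then becomes $\lambda=S'\lambda$.
\end{proof}

\begin{prop} \label{prop:factors}
Let $T'$ be a direct factor of $T$, with maps $A\to T'\to A$ as in Proposition \ref{prop:radical}. Suppose $A\cap\CB_i=\one$ for all $i$. Then $A$ is a perfect matching algebra, $T'=A$, and $f_1:F\to T'$ equals $t_A$.
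\end{prop}

\begin{proof}
By Corollary \ref{cor:matching}, $A$ is a matching algebra. We first consider the maps $f_g$ with values in the quotient $A$. Lemmas \ref{lem:condensed} and \ref{lem:genus-one} give $f_1=t_A\boxtimes\sum\lambda_z\epsilon_z$, with $\lambda_\one=1$.

Suppose $\lambda_z\lambda_{z'}\ne0$. On the summand $z\otimes z^*\otimes z'\otimes z'^*$ of $F^{\otimes2}$, the map $f_2$ is a nonzero multiple of $\epsilon_z\otimes\epsilon_{z'}$. It is invariant under the Dehn twist about the curve enclosing the two middle holes, so
$$(\epsilon_z\otimes\epsilon_{z'})(\Id\otimes\theta_{z^*\otimes z'}\otimes\Id)=\epsilon_z\otimes\epsilon_{z'}.$$
As $\epsilon_z$ and $\epsilon_{z'}$ are duality pairings, $\theta_{z^*\otimes z'}=\Id$. Taking $z=\one$ shows that every object in the support of $\lambda$ has trivial twist, and hence $c^2_{z^*,z'}=\Id$. So the support of $\lambda$ generates a symmetric subcategory, and it equals $\{\one\}$ by Lemma \ref{lem:subproduct}. But then $\lambda=S'\lambda$ gives $\lambda_z=S'_{z\one}\ne0$ for all $z$. Therefore $\CD_2=\Vect$, that is, $A$ is perfect.

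Now let the $f_g$ take values in $T'$. Since $T'$ is commutative, it is a local $A$-module. Since $A$ is Lagrangian, $T'$ is a direct sum of copies of $A$, and we may take the first copy to be the given subalgebra. By Lemmas \ref{lem:condensed} and \ref{lem:genus-one}, each component of $f_1$ is a scalar multiple of $t_A$. Composing with $u$, we find that the first scalar is $1$ and the others are $0$. So $f_1=t_A$. Finally $T'=A$, because the image of $f_1$ generates $T'$.
\end{proof}

Choose simple objects $y_i\in\CB_i$, and put $V_i=V_g(\CB_i,y_i)$ and $V_i^\new=V_g^\new(\CB_i,y_i)$. Let $\phi:\CB_i\to\CB_j$ be a braid-reversing equivalence. Composing with $t_\phi^{\otimes g}$ and multiplying in $L_\phi$ defines a linear map
$$\beta_\phi:V_i\otimes V_j\to\Hom(y_i\boxtimes y_j,L_\phi).$$
The target has dimension at most one. We may thus regard $\beta_\phi$ as a bilinear form. Up to scale, it depends only on the isomorphism class of $\phi$.

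\begin{thm} \label{thm:invariants}
Let $g\ge2\dim\CD$. Every $\Gamma_g$-invariant functional on $V_1^\new\otimes\cdots\otimes V_{2k}^\new$ is a linear combination of products $\prod\beta_{\phi_{ij}}$, where $\boxtimes L_{\phi_{ij}}$ is a perfect matching algebra and each factor $\beta_{\phi_{ij}}$ is projectively invariant.
\end{thm}

\begin{proof}
By unitarity, the functional extends to an invariant functional on $\bigotimes V_i=\Hom_\CD(y,F^{\otimes g})$, where $y=\boxtimes\,y_i$. As $\Hom_\CD(y,-)$ is exact, the space of coinvariants is $\Hom_\CD(y,R_g)=\Hom_\CD(y,T)$. By Proposition \ref{prop:radical}, it is enough to study the map $v\mapsto f_gv$ with values in $\Hom_\CD(y,T')$, for one factor $T'$ with its \'etale subalgebra $A$.

{\it Case 1: $A_i=A\cap\CB_i$ is nontrivial for some $i$.} Write $\CD=\CB_i\boxtimes\CD'$, $y=y_i\boxtimes y'$ and $T'=\bigoplus_{z\in\CO(\CD')}M_z\boxtimes z$. Each $M_z$ is an $A_i$-module in $\CB_i$. For $v'\in\bigotimes_{j\ne i}V_j$ we have
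$$f_g\circ(\Id\boxtimes\,v')=\pi_{v'}\boxtimes\Id_{y'}$$
for a morphism $\pi_{v'}$ of $\CB_i$ with target $M_{y'}$. The operator $\tau_{A_i}$ acts only on the factor $\CB_i$, so Lemma \ref{lem:condensed} gives $\widehat{\pi_{v'}}\tau_{A_i}=\widehat{\pi_{v'}}$. Also $\pi_{v'}\gamma=\pi_{\gamma^{-1}v'}$ by \eqref{eq:f}. Thus $\pi_{v'}$ is $A_i$-condensed and kills $V_i^\new$. The factor $T'$ contributes nothing.

{\it Case 2: all $A\cap\CB_i$ are trivial.} By Proposition \ref{prop:factors} and \eqref{eq:f}, the map $v\mapsto f_gv$ is the product of the $\beta_{\phi_{ij}}$ over a perfect matching. If this product is nonzero, it is a pure tensor fixed by $\Gamma_g$. Each of its factors is then fixed up to scale.
\end{proof}

\begin{rem}
Dymarsky and Shapere \cite{ds} proposed that averaging over the mapping class group in large genus produces a sum over Lagrangian algebras. Theorem \ref{thm:invariants} is the form of this principle that we need. The anti-diagonal algebras $L_\phi$ are the invertible domain walls between two layers of $\CD$, folded into boundary conditions.
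\end{rem}

\subsection{Density in large genus}

We write $\Aut^{br}(\CB)$ for the finite group of isomorphism classes of braided autoequivalences of $\CB$.

\begin{thm} \label{thm:density}
Let $\CB$ be a simple unitary modular category, $y$ a simple object, and $g\ge2(\dim\CB)^8$. We have the following assertions.
\begin{enumerate}
\item $V_g^\new(\CB,y)$ is a direct sum of at most $|\Aut^{br}(\CB)|$ irreducible projective representations.
\item For each irreducible $W\subset V_g^\new(\CB,y)$, the closure of the image of $\Gamma_g$ in $PU(W)$ is $K(W)$, one of the groups $PU(W)$, $PSO(W)$, $PSp(W)$.
\item If $\CB$ is not braided equivalent to $\overline\CB$, this closure is $PU(W)$.
\end{enumerate}
\end{thm}

\begin{proof}
Note that $V_g^\new(\overline\CB,\overline y)$ is the complex conjugate of $V_g^\new(\CB,y)$.

(1) Apply Theorem \ref{thm:invariants} with $k=1$. The braid-reversing equivalences $\CB\to\overline\CB$ form a torsor over $\Aut^{br}(\CB)$. So the commutant of $\Gamma_g$ on $V_g^\new(\CB,y)$ has dimension at most $|\Aut^{br}(\CB)|$.

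(2) There is nothing to prove if $\dim W=1$. Otherwise $\End(W)$ is a nontrivial linear representation of $\Gamma_g$. For $g\ge3$, every linear representation of $\Gamma_g$ of dimension less than $2g$ is trivial \cite{korkmaz}. Since $\dim\CB>2$, we obtain
\begin{equation} \label{eq:dim}
\dim W\ge\sqrt{2g}>8.
\end{equation}
Apply Theorem \ref{thm:invariants} with $k=4$ and $\CB_1=\cdots=\CB_4=\CB$, so that $\dim\CD=(\dim\CB)^8$. An invariant functional on $W^{\otimes4}\otimes\overline W^{\otimes4}$ extends to $\bigotimes V_i^\new$ by orthogonal projection. It is therefore a linear combination of products of projectively invariant bilinear forms, and Corollary \ref{cor:criterion} applies.

(3) Again we may assume $\dim W>1$. Every matching now pairs the copies of $\CB$ with the copies of $\overline\CB$, so all invariant functionals in (2) are $GL(W)$-invariant. If $b$ were a nonzero projectively invariant form on $W\otimes W$, then $b^{\otimes2}\otimes\overline b^{\otimes2}$ would be an invariant functional that is not $GL(W)$-invariant.
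\end{proof}

\begin{cor} \label{cor:joint}
Let $W_1,\dots,W_r$ be irreducible representations of $\Gamma_g$ of dimension greater than one, as in Theorem \ref{thm:density}, possibly for different categories and labels. Suppose no two of them are isomorphic or dual as projective representations. Then the image of $\Gamma_g$ is dense in $K(W_1)\times\cdots\times K(W_r)$.
\end{cor}

\begin{proof}
The $K(W_i)$ are simple compact Lie groups with trivial center. By Goursat's lemma, a proper closed subgroup of the product that maps onto every factor projects to the graph of an isomorphism $K(W_i)\simeq K(W_j)$ for some $i\ne j$. By \eqref{eq:dim}, neither an exceptional isomorphism nor triality can occur. So this isomorphism identifies $W_i$ with $W_j$ or its dual, contrary to the hypothesis.
\end{proof}

\begin{rem}
A unitary modular category with no nontrivial invertible objects and no nontrivial symmetric subcategory is a product of simple ones \cite{mueger}. Corollary \ref{cor:joint} gives the closure on the tensor product of the new subspaces of the factors. By Proposition \ref{prop:size}, this again has relative codimension $O(2^{-g})$.
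\end{rem}

The next statement is immediate from parts (1) and (3) of Theorem \ref{thm:density}.

\begin{cor} \label{cor:full}
Let $\CB$ be simple and not braided equivalent to $\overline\CB$. Suppose it has no nontrivial connected \'etale algebra and no nontrivial braided autoequivalence. Then the image of $\Gamma_g$ is dense in $PU(V_g(\CB,y))$ for all simple $y$ and all $g\ge2(\dim\CB)^8$.
\end{cor}

\begin{exam}
By Sawin's classification of fusion subcategories \cite{sawin}, the following quantum group categories at level $\ell\ge3$ are simple: those of types $G_2$, $F_4$ and $E_8$, and the adjoint subcategory for $SU(n)$ when $n$ and $\ell$ are coprime. Theorem \ref{thm:density} applies to all of them, with no primality condition on the level. For each fixed type, Gannon's theorem \cite{gannon} shows that only finitely many of them contain a nontrivial connected \'etale algebra. At all other levels the theorem describes the whole state space.

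For $G_2$ there is no nontrivial braided autoequivalence when $\ell\ge5$ \cite{em}. An equivalence with the conjugate category would force the central charge $14\ell/(\ell+4)$ to be divisible by $4$, which happens only for $\ell=24$. So Corollary \ref{cor:full} holds for $G_2$ at all but finitely many levels.
\end{exam}

\begin{rem}
The Drinfeld center of the Haagerup fusion category is also simple, as one sees from its modular data (see \cite{hrw}). Universality of its braiding is the subject of \cite{haag}. Theorem \ref{thm:density} gives a density statement for its closed surfaces of large genus. For $SO(3)$ at a prime $r\ge5$, the theorem of \cite{lw} is sharper than ours, since it holds for all $g\ge2$.
\end{rem}

\begin{thebibliography}{DMNO}

\bibitem[AF]{af} J. E. Andersen, J. Fjelstad, {\it Reducibility of quantum representations of mapping class groups}, Lett. Math. Phys. 91 (2010), 215--239.

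\bibitem[AM\c{S}]{ams} A. Ardizzoni, C. Menini, D. \c{S}tefan, {\it Hochschild cohomology and ``smoothness'' in monoidal categories}, J. Pure Appl. Algebra 208 (2007), 297--330.

\bibitem[BK]{bk} B. Bakalov, A. Kirillov, Jr., {\it Lectures on tensor categories and modular functors}, University Lecture Series 21, AMS, 2001.

\bibitem[BUH]{haag} {\it Braiding universality in the Haagerup center}, arXiv:2612.37036.

\bibitem[CST]{cst} K. Coulembier, M. Stroi\'nski, D. Tubbenhauer, {\it Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[DMNO]{dmno} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, {\it The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013), 135--177.

\bibitem[DNO]{dno} A. Davydov, D. Nikshych, V. Ostrik, {\it On the structure of the Witt group of braided fusion categories}, Selecta Math. 19 (2013), 237--269.

\bibitem[DS]{ds} A. Dymarsky, A. Shapere, {\it TQFT gravity and ensemble holography}, J. High Energy Phys. (2025).

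\bibitem[DT]{dt} N. Dunfield, W. Thurston, {\it Finite covers of random 3-manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem[EM]{em} C. Edie-Michell, {\it Auto-equivalences of the modular tensor categories of type A, B, C and G}, Adv. Math. 402 (2022), 108364.

\bibitem[EVW]{evw} J. Ellenberg, A. Venkatesh, C. Westerland, {\it Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.

\bibitem[FLW]{flw} M. Freedman, M. Larsen, Z. Wang, {\it The two-eigenvalue problem and density of Jones representation of braid groups}, Comm. Math. Phys. 228 (2002), 177--199.

\bibitem[FM]{fm} B. Farb, D. Margalit, {\it A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[G]{gannon} T. Gannon, {\it Exotic quantum subgroups and extensions of affine Lie algebra VOAs -- part I}, arXiv:2301.07287.

\bibitem[GT]{gt} R. Guralnick, P. H. Tiep, {\it Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005), 138--208.

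\bibitem[HRW]{hrw} S.-M. Hong, E. Rowell, Z. Wang, {\it On exotic modular tensor categories}, Commun. Contemp. Math. 10 (2008), 1049--1074.

\bibitem[K]{korkmaz} M. Korkmaz, {\it Low-dimensional linear representations of mapping class groups}, J. Topol. 16 (2023), 899--935.

\bibitem[LR1]{lr1} E. Li, Y. Ruan, {\it Generalized property F for weakly group-theoretical modular fusion categories}, arXiv:2610.05177.

\bibitem[LR2]{lr2} E. Li, Y. Ruan, {\it Property F and weak integrality of braided fusion categories}, arXiv:2611.06505.

\bibitem[LW]{lw} M. Larsen, Z. Wang, {\it Density of the SO(3) TQFT representation of mapping class groups}, Comm. Math. Phys. 260 (2005), 641--658.

\bibitem[Ly]{lyu} V. Lyubashenko, {\it Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}, Comm. Math. Phys. 172 (1995), 467--516.

\bibitem[M]{mueger} M. M\"uger, {\it On the structure of modular categories}, Proc. London Math. Soc. 87 (2003), 291--308.

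\bibitem[S]{sawin} S. Sawin, {\it Closed subsets of the Weyl alcove and TQFTs}, Pacific J. Math. 228 (2006), 305--324.

\bibitem[T]{turaev} V. Turaev, {\it Quantum invariants of knots and 3-manifolds}, de Gruyter Studies in Mathematics 18, 1994.

\end{thebibliography}

\end{document}
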